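\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bK}{\mathbf K}
\newcommand{\bC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{A uniform de Franchis theorem for curves of bounded gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the number of non-constant holomorphic maps from a compact Riemann surface $B$ to a compact Riemann surface of genus $g\ge2$ is bounded in terms of $g$ and the gonality of $B$ alone. The general bounds known so far grow at least exponentially with the genus of $B$. Our result settles, for isotrivial curves over complex function fields, the uniformity problem of Caporaso-Harris-Mazur in the strong form of Abramovich and Pacelli, where the field varies among extensions of bounded degree. We show that an unbounded collection of maps would satisfy an algebraic differential equation. By interpolation we then place many of the maps on one foliated surface of small degree, contradicting the Bogomolov-Sommese theorem.
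\end{abstract}

\section{Introduction}

Let $B$ and $X$ be smooth connected complex projective curves, with $X$ of genus $g\ge2$. By the theorem of de Franchis~\cite{dF} there are only finitely many non-constant morphisms $B\to X$. Howard-Sommese~\cite{HS} bounded their number in terms of the genus of $B$, and the estimate was improved by Kani~\cite{Ka}, Tanabe~\cite{Ta}, Naranjo-Pirola~\cite{NP} and others. For fixed $g$ these bounds grow at least exponentially with the genus of $B$.

Morphisms $B\to X$ are the rational points of $X$ over the function field $\C(B)$, and the analogy with number fields suggests that much more is true. Caporaso-Harris-Mazur~\cite{CHM} deduced from Lang's conjecture that the number of rational points on a curve of genus $g$ over a fixed number field is bounded in terms of $g$. Under the same conjecture, Abramovich~\cite{Ab} and Pacelli~\cite{Pa} showed that the bound should depend on the field only through its degree. The counterpart of the degree for $\C(B)$ is the \textit{gonality} of $B$, the least degree of a non-constant map $B\to\PP^1$. For torsion points of abelian varieties over function fields, a bound in terms of the gonality has recently been obtained by Looper-Yap~\cite{LY}. For points on curves, the uniform Mordell-Lang theorem of Dimitrov-Gao-Habegger and K\"uhne~\cite{DGH,Ku} gives a bound exponential in the Mordell-Weil rank, which is not known to be controlled by the gonality. Our main result is the following.

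\begin{theorem}\label{main}
For all integers $d\ge1$ and $g\ge2$ there is an integer $N(d,g)$ with the following property. If $B$ has gonality at most $d$ and $X$ has genus $g$, then there are at most $N(d,g)$ non-constant morphisms $B\to X$.
\end{theorem}

\noindent\textbf{Remark.} The proof uses an ultraproduct and gives no value for $N(d,g)$. Some dependence on $d$ is necessary, as one sees from the $n$ projections of a general curve in $X^n$. The theorem says that the gonality of \textit{every} curve in $X^n$ whose projections are distinct and non-constant tends to infinity with $n$.

\medskip
A curve over $\C(B)$ is called \textit{constant} if it is obtained by base change from $\C$, and \textit{isotrivial} if it becomes constant over a finite extension.

\begin{corollary}\label{twists}
If $B$ has gonality at most $d$, then a non-constant isotrivial smooth projective curve of genus $g\ge2$ over $\C(B)$ has at most
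$$N\bigl(84(g-1)d,\,g\bigr)+2g+2$$
rational points.
\end{corollary}

Non-isotrivial curves are not treated in this article. The closest result known to us is the recent theorem that a surface of general type contains only finitely many rational curves; see~\cite{EC}, where it is deduced from an inequality of OpenAI. Two maps from a hyperelliptic curve to $X$ give a rational curve on the quotient of $X\times X$ by the diagonal hyperelliptic involution. That theorem therefore yields the case $d=2$ of Theorem~\ref{main}, with a constant depending on $X$. For larger $d$ the same construction leads to varieties of higher dimension. We make no use of~\cite{EC}.

Several classical ideas enter the proof. Replacing a map by the pull-backs of differentials is the constant case of Manin's homomorphism~\cite{Ma}. The plan of finding a differential equation first and then studying its algebraic solutions goes back to Bogomolov~\cite{Bo}. The harmonic sum that produces our equation is the one familiar from the jet differentials of Green-Griffiths~\cite{GG}, and Lemma~\ref{stabilizer} is a linearized form of the stabilizer arguments of Berline-Lascar~\cite{BL}. Giving a small weight to a large collection of curves and optimizing that weight is a device used by Miyaoka~\cite{Mi}.

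The article is organized as follows. In Section~\ref{setting} we attach vectors of polynomials to the maps from a Galois cover of $\PP^1$, and define the generic map of an unbounded collection. In Section~\ref{ode} we prove that the generic map is differentially algebraic, so that the varieties swept out by its jets have bounded dimension. In Section~\ref{growth} we show that the degrees of these varieties are large compared with the degrees of the functions describing the first jet. In Section~\ref{counting} the two facts are combined to settle the Galois case, and the general case is reduced to it.

\section{Differentials on a Galois cover of the line}\label{setting}

Let $t:B\to\PP^1$ be a Galois cover with group $G$ of order $\gamma$, unramified over $\infty$, with $h$ branch points. Suppose that $B$ has genus $q\ge2$. By the Riemann-Hurwitz formula, every non-constant $f:B\to X$ satisfies
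\begin{equation}\label{RH}
\deg f^*K_X\le 2q-2\le\gamma h.
\end{equation}

\subsection{Polynomial coordinates}

\begin{lemma}\label{coordinates}
$(a)$ Put $\lambda=3\gamma$ and let $l\in\{1,3\}$. There are meromorphic $l$-differentials $\beta_1,\dots,\beta_\gamma$, linearly independent over $\C(t)$ and with polar divisors at most $2t^*(\infty)$, such that every holomorphic $l$-differential on $B$ is of the form $\sum p_i(t)\beta_i$, with polynomials $p_i$ of degree at most $\lambda h$.

$(b)$ Let $V$ be a complex representation of $G$ of dimension $a$. For a branch point $b$, let $c_b$ be the codimension in $V$ of the subspace fixed by an inertia group over $b$. Let $\mathcal E\subset t_*K_B\otimes V$ be the bundle of $G$-equivariant $V$-valued $1$-forms. Then $\mathcal E\cong\bigoplus_{i=1}^a\OO(a_i)$, where
$$\sum_i\max(a_i,0)\le\Bigl(1-\frac1\gamma\Bigr)\sum_bc_b.$$
\end{lemma}

\begin{proof}
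Since $H^1(B,K_B^l\otimes t^*\OO(1))=0$, every line bundle summand of $t_*K_B^l$ has degree at least $-2$. Its degree is at most $h^0(K_B^l)\le\lambda h$. Taking generators of the summands over $\mathbb A^1$ gives $(a)$.

In $(b)$ we have $a_i\ge-2$, because $\mathcal E$ is a direct summand of $t_*K_B\otimes V$. At a point over $b$ choose a parameter $s$ with $t-b=s^e$, and a basis of $V$ consisting of eigenvectors $v$ of the inertia group. Then $\mathcal E$ is locally generated by forms $s^{\mu-1}ds\otimes v$ with $1\le\mu\le e$, where $\mu=e$ exactly when $v$ is fixed. The cokernel of $t^*\mathcal E\to K_B\otimes V$ has length $\sum_v(\mu-1)$ at this point. The Riemann-Hurwitz formula now gives
$$\sum_i(a_i+2)=\sum_b\sum_v\Bigl(1-\frac\mu e\Bigr)\le\Bigl(1-\frac1\gamma\Bigr)\sum_bc_b.\qedhere$$
\end{proof}

\subsection{The generic map}

Theorem~\ref{main} will be deduced in Section~\ref{reduction} from the following statement.

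\begin{theorem}\label{galois}
Fix $g\ge2$, a finite group $G$, an element $\tau\in G$ and a rational number $0<\kappa\le1$. Consider covers $t:B\to\PP^1$ as above for which $\tau$ generates an inertia group over at least $h/\gamma$ branch points, and curves $X$ of genus $g$. The number of maps $f:B\to X$ such that
$$f\circ\tau\ne f\qquad\text{and}\qquad\deg f^*K_X\ge\kappa h$$
is bounded independently of $B$, $t$ and $X$.
\end{theorem}

Suppose that this is false, and take a sequence $(B_n,t_n,X_n)$ with sets $\mathcal P_n$ of such maps, $|\mathcal P_n|\to\infty$. We keep this assumption until the end of Section~\ref{interpolation}.

Fix a non-principal ultrafilter on the indices $n$, and let $\bC\subset\bK_0\subset\bK$ be the ultraproducts of the fields $\C\subset\C(t)\subset\C(B_n)$. The derivation $\partial=d/dt$ acts on $\bK$, with algebraically closed field of constants $\bC$, and commutes with $G$. The $X_n$ define a curve $X$ over $\bC$. The ultraproduct $\mathcal P$ of the $\mathcal P_n$ is an infinite subset of $X(\bK)$.

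A variety or a morphism over one of these fields is represented by a sequence of objects given by equations of bounded degree. Dimension, degree, irreducibility and smoothness carry over to almost all $n$; see~\cite{DS}. We say that we work \textit{at index $n$} when we have fixed finitely many such objects and an index at which their relevant properties hold, and we then drop $n$ from the notation. The constants $\kappa_1,\kappa_2,\dots$ below are positive and independent of $n$.

Fix also a non-principal ultrafilter $\mathcal V$ on $\mathcal P$. The family $(f)_{f\in\mathcal P}$ defines a point $\mathbf f$ of $X$ over the ultrapower $\bK^{\mathcal P}/\mathcal V$, on which $\partial$ and $G$ again act. We call $\mathbf f$ the \textit{generic map}. Let
$$L=\bK\langle\,\mathbf f\circ\sigma:\sigma\in G\,\rangle$$
be the differential field generated by its conjugates. As a subfield of an ultrapower, $L$ is a regular extension of $\bK$.

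Given a map $z$ from $\mathcal P$ to the $\bK$-points of a variety, the \textit{locus} of $z$ is the smallest closed subvariety containing $z(f)$ for $\mathcal V$-almost all $f$. It is geometrically irreducible, with generic point $z(\mathbf f)$, and the points $z(f)$ lying on it are Zariski dense in it.

\section{A differential equation for the generic map}\label{ode}

\begin{proposition}\label{finite}
The field $L$ has finite transcendence degree over $\bK$.
\end{proposition}

We first show that, if this fails, the jets of certain sums of maps are invariant under an abelian variety. We then exclude such an invariance by constructing an auxiliary section.

\subsection{Translation invariance}

Embed $X$ in its Jacobian $J$, and let $G$ act on $W=J^G$ by $(\sigma x)_{\sigma'}=x_{\sigma'\sigma}$. Each $f$ gives an equivariant map $F_f=(f\circ\sigma)_{\sigma\in G}:B\to W$. A point $F$ of $W$ over a differential extension of $\bK$ has a derivative $\partial F$, which we translate to $\Lie W$. Its jet
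$$j_mF=(F,\partial F,\dots,\partial^{m+1}F)\in W\times(\Lie W)^{m+1}$$
is additive in $F$. Let $Z_m$ be the locus of $f\mapsto j_mF_f$, and let $Z_m^{(\ell)}$ be the closure of the sum of $\ell$ copies of $Z_m$.

\begin{lemma}\label{stabilizer}
Suppose that $L$ has infinite transcendence degree. Then there are an integer $\ell$ and a $G$-stable abelian subvariety $A\subset W$ over $\bC$, on which $\tau$ acts non-trivially, such that $Z_m^{(\ell)}$ is invariant under $A\times\{0\}$ for every $m$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the fraction field of the tensor product over $\bK$ of copies $L_1,L_2,\dots$ of $L$, and let $F_i\in W(L_i)$ be the copy of $F_{\mathbf f}$. The ring $\mathcal D=\mathcal K[\partial]$ acts by Lie derivative on
$$\Omega_{\mathcal K/\bK}=\bigoplus_i\mathcal K\otimes_{L_i}\Omega_{L_i/\bK}$$
and preserves the summands. An invariant form $\theta\in(\Lie W)^*$ is closed and defined over the constants, so that $\partial(F^*\theta)=d(\theta(\partial F))$ for $F\in W(\mathcal K)$. Let $R(F)$ be the kernel of the $\mathcal D$-linear map
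$$\mathcal D\otimes_{\bC}(\Lie W)^*\longrightarrow\Omega_{\mathcal K/\bK},\qquad\theta\mapsto F^*\theta.$$
The elements of $R(F)$ of order at most $m+1$ form the conormal space at $j_mF$ of the Zariski closure of this point over $\bK$.

Write $R(F)^{\rm sat}$ for the set of elements that are torsion modulo $R(F)$. If $F$ is defined over a differential subfield $E\supset\bK$, then so is $R(F)$, and so is $R(F)^{\rm sat}$. Indeed, a finitely generated module over the principal ideal domain $E[\partial]$ is the sum of a free module and a module of finite dimension over $E$, and this decomposition persists over $\mathcal K$.

By the direct sum decomposition above, $R(F_1+\dots+F_\ell)=\bigcap_{i\le\ell}R(F_i)$. Choose $\ell$ so that the rank of this $\mathcal D$-module is minimal, and put
$$S=F_1+\dots+F_\ell,\qquad S'=F_{\ell+1}+\dots+F_{2\ell}.$$
Then $R(S)$, $R(S')$ and $R(S)\cap R(S')=R(S+S')$ have the same rank, so $R(S)^{\rm sat}=R(S')^{\rm sat}$. Let $R_m$ be the subspace of elements of order at most $m+1$ in this module. It is defined over each of the fields $L_1\cdots L_\ell$ and $L_{\ell+1}\cdots L_{2\ell}$, hence over their intersection $\bK$.

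The point $D=\mathbf f-\mathbf f\circ\tau$ of $J$ is non-zero, and the difference map $X\times X\to J$ has finite fibers away from $0$. Thus $\mathbf f$ is algebraic over $\bK(D)$. If $\bK\langle D\rangle$ had finite transcendence degree, the same would hold for $\bK\langle\mathbf f\rangle$, for its conjugates, and hence for $L$. So $\bK\langle D\rangle$ has infinite transcendence degree, and $D^*\omega$ is not $\mathcal D$-torsion for some invariant form $\omega$ on $J$. The form $\theta=(1-\tau^*){\rm pr}_1^*\omega$ is therefore not in $R(F_1)^{\rm sat}$, and a fortiori not in $R_m$.

It follows that there is an invariant vector field on $W\times(\Lie W)^{m+1}$, defined over $\bK$, which is annihilated by $R_m$ but not by $\theta$. It is tangent to $Z_m^{(\ell)}$, so it belongs to the Lie algebra of the stabilizer of $Z_m^{(\ell)}$. The identity component of this stabilizer is the product of an abelian subvariety $A_m\subset W$ and a vector group, and $\theta|_{A_m}\ne0$. Like every abelian subvariety of $W$, $A_m$ is defined over $\bC$.

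Since $F_f\circ\sigma=\sigma F_f$, the Galois conjugate of $Z_m^{(\ell)}$ by $\sigma$ is its image under the automorphism $\sigma$ of the ambient group. Hence $A_m$ is $G$-stable. The $A_m$ decrease with $m$, and we let $A$ be their eventual value. As $\theta|_A\ne0$, the action of $\tau$ on $A$ is non-trivial.
\end{proof}

\subsection{An auxiliary section}

\begin{proof}[Proof of Proposition~\ref{finite}]
Suppose the contrary, and take $\ell$ and $A$ from Lemma~\ref{stabilizer}. Put $a=\dim A$. Choose an ample line bundle $\mathcal L$ on $A$ with $G$-invariant class, and an equivariant homomorphism $\pi:W\to A$ restricting to an isogeny of $A$. Apply Lemma~\ref{coordinates}$(b)$ to $V=\Lie A$, and let $\beta_1,\dots,\beta_a$ generate the summands $\OO(a_i)$ over $\mathbb A^1$. Put
$$\Sigma=\sum_bc_b,\qquad\epsilon=\frac1{5\gamma}.$$
The hypothesis on $\tau$ gives $\Sigma\ge h/\gamma$. We will choose a large integer $m$, then a large integer $w$, and finally work at index $n$. The constants $\kappa_1,\kappa_2,\kappa_3$ will not depend on $m$ or $w$.

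\medskip\noindent\textit{Step 1: Coordinates.}
Let $\mathcal Q$ be the set of points
$$F=\gamma\,\pi(F_{f_1}+\dots+F_{f_\ell}),\qquad f_i\in\mathcal P,\quad j_mF_{f_i}\in Z_m.$$
At index $n$, such an $F$ is an equivariant map $B\to A$. By~(\ref{RH}) and the Cauchy-Schwarz inequality, $\deg F^*\mathcal L\le\kappa_1h$. Write $dF=\sum p_i(t)\beta_i$ with $\deg p_i\le a_i$, and let $Y$ be the Zariski closure of the points
$$P(F)=(\partial^jp_i)_{1\le i\le a,\ 0\le j\le m},\qquad F\in\mathcal Q.$$
It is an irreducible affine variety over $\bK_0$, say of dimension $k$. The coordinates $P(F)$ differ from $(\partial F,\dots,\partial^{m+1}F)$ by an invertible $\bK$-linear map. By Lemma~\ref{stabilizer}, the points $(F,P(F))$ are therefore Zariski dense in $A\times Y$ over $\bK$.

\medskip\noindent\textit{Step 2: The space of sections.}
Give the coordinate $P_{ij}$ the weight $\gamma j+1$. Let $H(w)$ be the dimension of the image in $\bK_0[Y]$ of the polynomials of weight at most $w$. It is asymptotic to a positive multiple of $w^k$. For a monomial order refining the weight, the standard monomials of weight at most $w$ form a basis of this image. A divisor of a standard monomial is standard, so the mean exponent of $P_{ij}$ in this basis is at most
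$$\frac1{H(w)}\sum_{l\ge1}H\bigl(w-l(\gamma j+1)\bigr)=(1+o(1))\frac{w}{(k+1)(\gamma j+1)}\qquad(w\to\infty).$$

Define the \textit{cost} of $\prod P_{ij}^{e_{ij}}$ to be $\gamma\sum e_{ij}\max(a_i,0)$. It bounds the number of poles on $B$ of the value of this monomial at $P(F)$. Put
$$Q=\frac{w\log m}{k+1}.$$
We have $\sum_{j=0}^m\gamma/(\gamma j+1)\le\gamma+1+\log m$, and $\sum\max(a_i,0)\le(1-5\epsilon)\Sigma$ by Lemma~\ref{coordinates}$(b)$. For $m$ large and then $w$ large, the mean cost is thus at most $(1-4\epsilon)\Sigma Q$. Hence at least $\epsilon H(w)$ of the basis monomials have cost at most $(1-3\epsilon)\Sigma Q$.

Let $r=\lfloor\epsilon Q/(2\gamma\kappa_1)\rfloor$. At index $n$, let $\mathcal S$ be the tensor product over $\C$ of the span of these monomials, the space $H^0(A,\mathcal L^r)$, and the space of polynomials in $t$ of degree at most $\epsilon\Sigma Q/(2\gamma)$. Then
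\begin{equation}\label{unknowns}
\dim\mathcal S\ge\kappa_2\,h\,Q^{a+1}H(w).
\end{equation}
For $\Psi\in\mathcal S$, the value $\Psi(F)$ at $(F,P(F))$ is a meromorphic section of $F^*\mathcal L^r$. If it is non-zero, its number of zeros is at most
\begin{equation}\label{zeros}
r\kappa_1h+\tfrac12\epsilon\Sigma Q+(1-3\epsilon)\Sigma Q\le(1-2\epsilon)\Sigma Q.
\end{equation}

\medskip\noindent\textit{Step 3: Conditions at a ramification point.}
Let $\tilde b\in B$ lie over a branch point $b$ with $c=c_b\ge1$. Write $t-b=s^e$ near $\tilde b$, and put $T=(1-\epsilon)cQ$. We impose linear conditions on $\Psi$, independent of $F$, which force
\begin{equation}\label{order}
\ord_s\Psi(F)\ge eT/\gamma.
\end{equation}

Let $\sigma$ generate the inertia group of $\tilde b$, and set
$$A'=(1+\sigma+\dots+\sigma^{e-1})A,\qquad A''=(1-\sigma)A.$$
These have dimensions $a-c$ and $c$ and are orthogonal for $\mathcal L$. So $\mathcal L$ pulls back to an exterior product $\mathcal L'\boxtimes\mathcal L''$ under the isogeny $A'\times A''\to A$. The point $F(\tilde b)$ is $\gamma$ times a fixed point of $\sigma$, hence lies in $A'$. Near $\tilde b$ we may thus write $F=F'+\exp\zeta$, with $F'$ valued in $A'$ and
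$$\zeta(s)=\int_0^s\sum_ip_i\,\beta_i''\in\Lie A'',$$
where $\beta_i''$ is the component of $\beta_i$ in $\Lie A''$. Expand $p_i$ under the integral in its Taylor series about the \textit{endpoint} $t(s)$. This gives
$$\zeta=\sum_{i}\sum_{j=0}^m b_{ij}(s)\,\partial^jp_i+\varrho,\qquad
b_{ij}(s)=\int_0^s\frac{(t(s')-t(s))^j}{j!}\,\beta_i''(s').$$
Here $\ord_s\varrho\ge e(m+1)$, while $b_{ij}$ is independent of $F$ and
\begin{equation}\label{weights}
\ord_sb_{ij}\ge ej+1\ge\frac e\gamma(\gamma j+1).
\end{equation}

Trivialize $\mathcal L''$ near $0$, and expand the sections of $\mathcal L^r$ as power series in $\zeta$ with coefficients in $H^0(A',\mathcal L'^{\,r})$. Substituting $\zeta=\sum b_{ij}P_{ij}+\varrho$, we obtain
$$\Psi=\sum_{\alpha\in\mathbb N^c}\varrho^\alpha\sum_{l\ge0}s^l\,\Psi_{\alpha,l},\qquad
\Psi_{\alpha,l}\in H^0(A',\mathcal L'^{\,r})\otimes\C[P].$$
By~(\ref{weights}), $\Psi_{\alpha,l}$ has weight at most $w+\gamma l/e$. Put $l_0=\lceil eT/\gamma\rceil$. The terms with $|\alpha|\ge T/m$ or $l\ge l_0$ already vanish to the order required in~(\ref{order}). The remaining terms have weight at most $w+T$.

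Consider the polynomials in $P$ of weight at most $w+T$ over $\C((s))$, modulo those in the ideal of $Y$. The polynomials with coefficients in $\C[[s]]$ map onto a free $\C[[s]]$-module $\mathcal M$ of rank $H(w+T)$ in this quotient. For each $|\alpha|<T/m$ we require that the image of $\sum_{l<l_0}s^l\Psi_{\alpha,l}$ lie in $H^0(A',\mathcal L'^{\,r})\otimes s^{l_0}\mathcal M$. Since $P(F)$ lies on $Y$ and has coordinates in $\C[[s]]$, this implies~(\ref{order}). The number of linear conditions over $\C$ is at most
$$(T+1)\,(T/m+1)^c\,r^{a-c}h^0(A',\mathcal L')\,H(w+T).$$

\medskip\noindent\textit{Step 4: Conclusion.}
The ratio $T/w$ does not depend on $w$, and
$$\lim_{w\to\infty}\frac{H(w+T)}{H(w)}=\Bigl(1+\frac Tw\Bigr)^k\le m^{(1-\epsilon)c}.$$
There are at most $\gamma h$ points $\tilde b$, and $c\ge1$ at each of those considered. For $w$ large, the total number of conditions is therefore at most
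$$\kappa_3\,m^{-\epsilon}\,h\,Q^{a+1}H(w).$$
Choose $m$ with $\kappa_3m^{-\epsilon}<\kappa_2$. By~(\ref{unknowns}) there is a non-zero solution $\Psi$ for almost all $n$. By~(\ref{order}), $\Psi(F)$ has at least $\sum_b(1-\epsilon)c_bQ=(1-\epsilon)\Sigma Q$ zeros, so it vanishes by~(\ref{zeros}).

For each $F\in\mathcal Q$ this holds for almost all $n$. The solutions thus define a non-zero element of $H^0(A,\mathcal L^r)\otimes_{\bC}\bK_0[Y]$ which vanishes on a Zariski dense subset of $A\times Y$. This is a contradiction.
\end{proof}

\section{Degrees of the jet varieties}\label{growth}

Fix a non-zero $\omega\in H^0(X,K_X)$ and a basis $\eta_0,\eta_1,\dots$ of $H^0(X,K_X^3)$. For $f\in\mathcal P$ put
$$u_\omega=\frac{f^*\omega}{dt},\qquad u_i=\frac{f^*\eta_i}{dt^3}.$$
Let $p(f)$ be the vector of all the polynomial coordinates of $f^*\omega$ and the $f^*\eta_i$ given by Lemma~\ref{coordinates}$(a)$. For $m\ge1$ put
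$$\xi(f)=(p,\partial p,\dots,\partial^mp)\in\mathbb A^\nu(\bK_0).$$
At index $n$, the coordinates of $\xi(f)$ are polynomials in $t$ of degree at most $\lambda h$. It is essential that this bound does not depend on $m$.

From now on $Y\subset\mathbb A^\nu$ denotes the locus of $\xi$, $k$ its dimension and $\delta$ its degree. The entries of $p$ are $\bK$-linear combinations of the conjugates of $u_\omega$ and the $u_i$, so $\bK(Y)\subset L$. Also $p(f)$ determines $f$. By Proposition~\ref{finite},
\begin{equation}\label{dimension}
1\le k\le\operatorname{tr.deg}(L/\bK)<\infty.
\end{equation}
The function $u_\omega$ and the functions $\partial^ju_i$, $j\le m$, are $\bK$-linear forms in $\xi$. For a regular function $u$ on $Y$, let $\deg_Yu$ be the degree of a general level hypersurface $\{u=c\}\subset Y$, with $\deg_Yu=0$ if $u$ is constant. The next statement is a form of the non-archimedean Schwarz lemma.

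\begin{proposition}\label{schwarz}
We have $\sum_i\deg_Yu_i\le\kappa_4\,\delta/m$, with $\kappa_4$ independent of $m$.
\end{proposition}

\begin{proof}
The Wronskians $\eta_i\,d\eta_j-\eta_j\,d\eta_i\in H^0(X,K_X^7)$ have no common zero, because $K_X^3$ is very ample. By Serre vanishing, for some $l\ge7$ each $\eta_a^l$ is a combination of their cubes whose coefficients are forms $E_{aij}$ of degree $l-7$ in the $\eta_i$, defined over $\bC$. Pulling back by $\mathbf f$, we get identities in $L$:
\begin{equation}\label{wronskian}
u_a^l=\sum_{i,j}E_{aij}(u)\,(u_i\partial u_j-u_j\partial u_i)^3.
\end{equation}

Let $|\cdot|$ be a non-archimedean absolute value on $\bK(Y)$, trivial on $\bK$, and put $T=\max(1,|\xi_1|,\dots,|\xi_\nu|)$. The Taylor polynomials
$$U_i(z)=\sum_{j=0}^m\frac{\partial^ju_i}{j!}z^j$$
have coefficients of absolute value at most $T$. By~(\ref{wronskian}), the polynomial
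$$U_a^l-\sum_{i,j}E_{aij}(U)\,(U_iU_j'-U_jU_i')^3$$
is divisible by $z^m$, and its coefficients are bounded by $T^l$.

Let $0<\rho<T^{-l/m}$, and let $\|\sum c_jz^j\|=\max|c_j|\rho^j$ be the Gauss norm. It is multiplicative and satisfies $\|U_i'\|\le\|U_i\|/\rho$. The last displayed polynomial has norm at most $1$. With $\|U\|=\max\|U_i\|$ we obtain
$$\|U\|^l\le\max\bigl(1,\ \|U\|^{l-1}\rho^{-3}\bigr),$$
so $|u_i|\le\|U\|\le\rho^{-3}$. Letting $\rho$ increase gives $|u_i|\le T^{3l/m}$.

Apply this to the prime divisors of the normalization of the projective closure of $Y$. It shows that the polar divisor of $u_i$ is at most $3l/m$ times the pull-back of the hyperplane at infinity. Hence $\deg_Yu_i\le3l\delta/m$.
\end{proof}

\section{Counting the maps}\label{counting}

\subsection{Maps lying on a common surface}

In this subsection we work over $\C$, at a fixed index $n$. Let $\Pi\to B\times X$ be the $\PP^1$-bundle of tangent directions. On $\Pi$ there is a tautological sequence
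$$0\to M\to K_B\oplus K_X\to\Theta\to0,$$
in which $M$ consists of the forms annihilating the given direction. We omit pull-backs from the notation. Since $K_B^2=K_X^2=0$, comparing second Chern characters gives
\begin{equation}\label{chern}
M^2=-\Theta^2.
\end{equation}
We also have $K_\Pi=2M$. The tangent directions to the graph of a map $f$ define a section $\tilde f:B\to\Pi$, with $\tilde f^*\Theta=K_B$ and $\tilde f^*M=f^*K_X$.

We use the Bogomolov-Sommese theorem (\cite{EV}, Corollary 6.9) in the following form: if $C$ is a smooth divisor on a smooth complex projective surface $S$, then no invertible subsheaf of $\Omega_S^1(\log C)$ is big.

\begin{proposition}\label{surface}
Let $S$ be a smooth connected projective surface with a morphism $S\to\Pi$ such that $S\to B\times X$ is generically finite. Let $b$ be the degree of $\Theta$ on a fiber of $S\to B$. Let $C_1,\dots,C_N$, $N\ge1$, be distinct sections of $S\to B$ lying over sections $\tilde f_i$, with $f_i\in\mathcal P_n$. Suppose that, for some integer $\Lambda\ge1$,
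$$C_i^2-C_i\cdot\sum_{j\ne i}C_j\ge-\Lambda h\qquad(1\le i\le N).$$
Then $N\le3\gamma\kappa^{-2}\Lambda b$.
\end{proposition}

\begin{proof}
Blow up points lying on at least two of the $C_i$ until the curves are disjoint. A blow-up at a point of $C_i$ lowers $C_i^2$ by $1$ and lowers $C_i\cdot\sum_{j\ne i}C_j$ by at least $1$. We may therefore assume that $C=\sum C_i$ is smooth and that $C^2\ge-N\Lambda h$.

The map $K_B\to\Theta$ is non-zero on $S$, so $b\ge0$. Suppose that $N>3\gamma\kappa^{-2}\Lambda b$. The class $\Theta-(b/N)C$ has degree $0$ on a fiber, so its square is non-positive by the Hodge index theorem. As $\Theta\cdot C_i=2q-2\le\gamma h$, we get
$$\Theta^2\le2\gamma bh+\frac{b^2\Lambda h}N\le3\gamma bh.$$
Put $\beta=\kappa/\Lambda\le1$. By~(\ref{chern}) and the inequality $M\cdot C_i\ge\kappa h$,
$$(M+\beta C)^2\ge-3\gamma bh+2\beta N\kappa h-\beta^2N\Lambda h=\Bigl(\frac{\kappa^2N}\Lambda-3\gamma b\Bigr)h>0.$$
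The degree of $M+\beta C$ on a fiber is at least $\beta N-b>0$. Hence $M+\beta C$ is big, and so is $M+C$.

On the other hand, $M\to\Omega_S^1$ is injective because $S\to B\times X$ is generically finite, and its image annihilates the tangent bundle of $C$. In local coordinates with $C=\{y=0\}$, the image is generated by a form $\varphi_1y\,dx+\varphi_2\,dy$ with $\varphi_1,\varphi_2$ holomorphic. Thus $M\otimes\OO(C)$ embeds in $\Omega_S^1(\log C)$, contradicting the Bogomolov-Sommese theorem.
\end{proof}

The surfaces we construct may be very singular. The following consequence of adjunction controls self-intersections on their resolutions.

\begin{lemma}\label{adjunction}
Let $Z$ be a smooth projective variety of dimension $c+2$. Let $\varphi_1,\dots,\varphi_c$ be sections of line bundles $H_1,\dots,H_c$ which vanish on an irreducible curve $C$ and have independent differentials at its general point. Let $S_0$ be the component of their zero set containing $C$, and let $S$ be the minimal resolution of its normalization $S_1$. Then the strict transform $C'$ of $C$ satisfies
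$$K_S\cdot C'\le\Bigl(K_Z+\sum H_j\Bigr)\cdot C.$$
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the line bundle $K_Z+\sum H_j$. The Koszul complex of the $\varphi_j$ maps to $\OO_{S_0}$. Applying $\mathcal Ext^c(-,\omega_Z)$ and restricting to $S_0$ gives a map $\omega_{S_0}\to\mathcal A|_{S_0}$, which is an isomorphism near the general point of $C$. Composing with the trace map gives $\omega_{S_1}\to\mathcal A|_{S_1}$. Thus $K_S+\Delta\sim\mathcal A|_S$ for a divisor $\Delta$ which does not contain $C'$ and has effective image on $S_1$. As the resolution is minimal, $K_S$ and hence $-\Delta$ are nef over $S_1$. By the negativity lemma (\cite{KM}, Lemma 3.39) $\Delta$ is effective, so $\Delta\cdot C'\ge0$.
\end{proof}

\subsection{Interpolation and the case of Galois covers}\label{interpolation}

\begin{proof}[Proof of Theorem~\ref{galois}]
Fix $m$, and let $Y\subset\mathbb A^\nu$, $k$ and $\delta$ be as in Section~\ref{growth}. We will bound $m$, which is absurd since $m$ is arbitrary. The notation $O_m(\cdot)$ refers to constants independent of $n$ and of the integer $r$ introduced below.

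\medskip\noindent\textit{Step 1: Equations for $Y$.}
The ideal of $Y$ in any bounded degree is the kernel of a matrix whose entries are monomials in finitely many points $\xi(f)$. By Cramer's rule it is spanned by polynomials whose coefficients are polynomials in $t$ of degree $O_m(h)$. Choose such polynomials $g_1,\dots,g_{\nu-k}$ with generically independent differentials along $Y$.

The function $z_0=u_1/u_0$ is non-constant on $Y$, since $\eta_1/\eta_0$ has finite fibers on $X$. Complete it to a transcendence basis of $\bK(Y)$ by coordinate functions $z_1,\dots,z_{k-1}$ of $\mathbb A^\nu$.

The point $\mathbf f$ has tricanonical coordinates $(u_0:u_1:\cdots)$, and its derivative is determined by $u_\omega$. So there is a rational map $(x,x')$ from $Y$ to the tangent bundle of $X$ such that
\begin{equation}\label{tangent}
\omega(x')=u_\omega,\qquad\eta_i(x'^{\otimes3})=u_i.
\end{equation}
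Let $Y^\circ$ be a dense open subset on which this map is regular, $u_0u_\omega\ne0$, and the $dg_j$ and $dz_a$ form a basis of the cotangent space of $\mathbb A^\nu$. If $\xi(f)\in Y^\circ$, then $(x,x')$ sends $\xi(f)$ to $(f,\partial f)$.

\medskip\noindent\textit{Step 2: A curve through many points.}
Let $\chi(r)\sim\delta r^k/k!$ be the dimension of the space of polynomials of degree at most $r$ restricted to $Y$. Choose $\chi(r)$ monomials of degree at most $r$, and $\chi(r)$ maps $f$ with $\xi(f)\in Y^\circ$, whose evaluation matrix is invertible. We now work at index $n$.

Define the \textit{size} of $v\in\C[t][\xi]$ to be $\deg_tv+\lambda h\deg_\xi v$. It bounds the degree of the polynomial $v(\xi(f))\in\C[t]$. The combinations of our monomials with coefficients of degree at most $r\lambda h$ in $t$ form a complex vector space of dimension $\chi(r)(r\lambda h+1)$. No non-zero element of this space vanishes at all the chosen maps. Take a minimal subset $f_1,\dots,f_N$ with this property. Each map imposes at most $2r\lambda h+1$ conditions, so
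\begin{equation}\label{lower}
N\ge\chi(r)/2.
\end{equation}
By minimality there are polynomials $v_i$, of degree at most $r$ in $\xi$ and size at most $2r\lambda h$, such that $v_i(\xi(f_j))=0$ exactly when $j\ne i$. Put
$$\psi_a=\sum_{i=1}^Nv_i^2\,\bigl(z_a-z_a(\xi(f_i))\bigr),\qquad1\le a\le k-1.$$
These polynomials have degree at most $2r+1$ in $\xi$ and size at most $(4r+2)\lambda h$. They vanish at every $\xi(f_i)$, and $d\psi_a=v_i^2\,dz_a$ at that point. Consequently, near each $\xi(f_i)$, the equations $g_j=\psi_a=0$ cut out transversally a curve in $Y$ over $\C(B)$, with local coordinate $z_0$.

Let $\Gamma$ run through the irreducible components of this zero set that contain some $\xi(f_i)$. Intersecting with a general level hypersurface of $u_i$, B\'ezout's inequality and Proposition~\ref{schwarz} give
\begin{equation}\label{bezout}
\sum_\Gamma\sum_i\deg(u_i|_\Gamma)\le(2r+1)^{k-1}\kappa_4\,\delta/m.
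\end{equation}

\medskip\noindent\textit{Step 3: The surfaces.}
In $Z=\Pi\times\PP^\nu$ consider the sections $C_i=(\tilde f_i,\xi(f_i))$ over $B$. They satisfy the $\nu+1$ equations
\begin{equation}\label{equations}
g_j=0,\qquad\psi_a=0,\qquad u_0\eta_1-u_1\eta_0=0,\qquad\omega-u_\omega\,dt=0,
\end{equation}
the last of which is read in $\Theta$. After homogenization, a polynomial in $\C[t][\xi]$ is a section of a line bundle whose degree on $C_i$ is at most $\gamma$ times its size. By Lemma~\ref{coordinates}$(a)$, the last two equations are sections of
$$3K_B+3K_X+t^*\OO(2)+\OO_{\PP^\nu}(1)\quad\text{and}\quad\Theta+t^*\OO(2)+\OO_{\PP^\nu}(1),$$
which have degree $O(h)$ on $C_i$. Also $K_Z\cdot C_i\le2M\cdot C_i\le2\gamma h$.

At the general point of $\tilde f_i$, the functions $t$, $\eta_1/\eta_0$ and $\omega/dt$ are local coordinates on $\Pi$. Hence the equations~(\ref{equations}) have independent differentials at the general point of $C_i$, and the surface they define there is generically finite over $B\times X$. By~(\ref{tangent}), its generic fiber over $B$ is the closure of the graph of $(x,x')$ on the component $\Gamma$ through $\xi(f_i)$. Let $S_\Gamma$ be the minimal resolution of the normalization of this surface.

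On $S_\Gamma$, Lemma~\ref{adjunction} gives
$$C_i^2=2q-2-K_{S_\Gamma}\cdot C_i\ge-4(k-1)\gamma\lambda rh-O_m(h).$$
The divisor of $v_i$ on $S_\Gamma$ does not contain $C_i$, but contains every other $C_j$ lying on $S_\Gamma$. Summing over those curves,
$$C_i\cdot\sum_{j\ne i}C_j\le2\gamma\lambda rh.$$
So Proposition~\ref{surface} applies to every $S_\Gamma$ with $\Lambda=4k\gamma\lambda r+O_m(1)$.

The degree $b_\Gamma$ of $\Theta$ on the generic fiber is the number of zeros of $dt$, that is, the number of poles of $x'$. The $\eta_i$ have no common zero, so~(\ref{tangent}) gives $3b_\Gamma\le\sum_i\deg(u_i|_\Gamma)$.

\medskip\noindent\textit{Step 4: Conclusion.}
Sum the inequality of Proposition~\ref{surface} over $\Gamma$. By~(\ref{lower}) and~(\ref{bezout}),
$$\frac{\chi(r)}2\le\gamma\kappa^{-2}\bigl(4k\gamma\lambda r+O_m(1)\bigr)(2r+1)^{k-1}\frac{\kappa_4\delta}m.$$
This inequality no longer involves $n$. Dividing by $\delta r^k$ and letting $r\to\infty$, we find
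$$m\le2^{k+2}\,k\cdot k!\,\gamma^2\lambda\kappa^{-2}\kappa_4.$$
By~(\ref{dimension}) the right-hand side is bounded independently of $m$. This is the desired contradiction.
\end{proof}

\subsection{The case of an arbitrary curve of bounded gonality}\label{reduction}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t:B'\to\PP^1$ have degree at most $d$. We may assume that it is unramified over $\infty$. A non-constant map $f:B'\to X$ determines an intermediate field $\C(t)\cdot f^*\C(X)$ of $\C(B')/\C(t)$, and there are at most $2^d$ intermediate fields. Replacing $B'$ by the corresponding curves, it suffices to bound the number of $f$ such that
$$\C(t)\cdot f^*\C(X)=\C(B').$$

For such an $f$, the Castelnuovo-Severi inequality bounds the genus of $B'$ by $(g+d)\deg f$. The number $h$ of branch points of $t$ is therefore at most $(2g+4d)\deg f$. Let $B$ be the Galois closure of $t$, with group $G$ of order $\gamma\le d!$, and write $B'=B/G'$. The cover $B\to\PP^1$ has the same branch points. Viewed on $B$, the map $f$ satisfies $\deg f^*K_X\ge\kappa h$ with $\kappa=1/(g+2d)$, and its stabilizer in $G$ is exactly $G'$.

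Over each branch point choose a point of $B'$ where $t$ ramifies, a point of $B$ above it, and a generator of its inertia group. This generator is not in $G'$. Some element $\tau$ is chosen at least $h/\gamma$ times, and $f\circ\tau\ne f$ for all the maps under consideration. There are finitely many pairs $(G,\tau)$ up to isomorphism, so Theorem~\ref{galois} gives a bound depending only on $d$ and $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{twists}]
The curve is the twist of a complex curve $X$ by a Galois cover $\widetilde B\to B$ whose group $H$ is a non-trivial subgroup of $\operatorname{Aut}(X)$. Its rational points are the $H$-equivariant morphisms $\widetilde B\to X$. As $|H|\le84(g-1)$, the curve $\widetilde B$ has gonality at most $84(g-1)d$, and Theorem~\ref{main} bounds the number of non-constant morphisms. The constant ones are fixed points of $H$, and a non-trivial automorphism of $X$ has at most $2g+2$ fixed points.
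\end{proof}

\end{document}
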